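# On generically trivial torsors under non-reductive group schemes

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

In 1958, Serre and Grothendieck asked whether a torsor over a nonsingular variety is Zariski-locally trivial as soon as it has a rational section. Over a field, the answer is now known for every smooth group:

**1.1 Theorem** ([CTO], [Ra], [BČS]) *Let $H$ be a smooth algebraic group over a field, and let $R$ be a local ring of a smooth variety over that field. An $H$-torsor over $R$ which has a section over $\operatorname{Frac}R$ is trivial.*

We prove the counterpart of this theorem over $\mathbb Z$, and more generally over a discrete valuation ring (DVR). For *reductive* group schemes, this is the unramified case of the Grothendieck–Serre conjecture. It was established for constant groups by Guo–Liu [GL], for totally isotropic groups by Česnavičius–Fedorov [ČF], and recently in general by Liu [Li].

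Over a DVR, however, a reductive group has many other models. Among them are the Bruhat–Tits schemes, the congruence subgroups, the automorphism groups of lattices, and the quasi-reductive group schemes of Prasad and Yu [PY], which need not even be smooth. Our result covers all models of all algebraic groups.

Let $O$ be a DVR of characteristic 0, with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. By a *model* we mean a flat separated $O$-group scheme of finite type. It need not be affine, smooth or fiberwise connected. A regular local $O$-algebra $(R,\mathfrak m)$ is *unramified* if $\pi\in\mathfrak m\smallsetminus\mathfrak m^2$. Its localization $R_{(\pi)}$ is then a DVR. Torsors are taken in the fppf topology.

**1.2 Theorem** *Assume that $\kappa$ is perfect. Let $H$ be a model and $R$ an unramified regular local $O$-algebra. Then*

(a) *an $H$-torsor over $R$ which has a section over $R_{(\pi)}$ is trivial;*

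(b) *if $H$ is smooth, the map $H^1(R,H)\to H^1(R_{(\pi)},H)$ is injective;*

(c) *more generally, let a smooth model $A$ act on $H$ by group automorphisms, and let $G$ be the twist of $H_R$ by an $A$-torsor over $R$. Then a $G$-torsor over $R$ which has a section over $R_{(\pi)}$ is trivial.*

Assertion (a) is the case $A=1$ of (c), and (b) is the case where $A=H$ acts by conjugation. The examples in §7 show that $R_{(\pi)}$ cannot be replaced by $\operatorname{Frac}R$, that $G$ cannot be an arbitrary flat $R$-group, and that the theorem is false for ramified $R$. We do not address the ramified case of the conjecture for reductive groups.

For a reductive group, a section over $\operatorname{Frac}R$ gives one over $R_{(\pi)}$ by the theorem of Nisnevich and Guo [Gu]. Thus (c), with $H$ a semisimple Chevalley scheme and $A=\operatorname{Aut}H$, contains Liu's theorem for semisimple groups over $R$.

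**1.3 Corollary** *Let $H$ be a flat separated group scheme of finite type over $\mathbb Z$, and $X$ a smooth $\mathbb Z$-scheme of finite type. An $H$-torsor over $X$ is Zariski-locally trivial if it has a section over an open subset which is dense in every fiber.*

The next two statements hold under the hypotheses of Theorem 1.2. Even when $H$ is reductive, their proofs pass through non-reductive models.

**1.4 Corollary** *Let $H$ be smooth and $n\geqslant1$. An element of $H(R/\pi^n)$ lifts to $H(R)$ if and only if its image in $H(R_{(\pi)}/\pi^n)$ lifts to $H(R_{(\pi)})$.*

**1.5 Corollary** *Let $H$ act on a separated $O$-scheme $V$, and let $v\in V(O)$ and $v'\in V(R)$. If $v'$ is $H$-conjugate to $v$ both fppf-locally on $R$ and over $R_{(\pi)}$, then $v'\in H(R)\,v$.*

For example, take $O=\mathbb Z_{(2)}$ and a unimodular symmetric bilinear form over $R$ which is not alternating modulo $\mathfrak m$. If it has an orthonormal basis over $R_{(2)}$, then it has one over $R$.

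As in Fedorov–Panin [FP], we join the given torsor to the trivial one by a torsor over $\mathbb P^1_R$. Two properties of reductive groups are unavailable. Torsors no longer extend over points of codimension two, a property on which [GL] rests. Also, tori and root subgroups of the special fiber no longer lift to finite étale covers.

The main new step is Proposition 3.2, which replaces the first property. Instead of extending a torsor over a missing point, we cancel its singularity there against a slightly displaced copy of its inverse. This takes place over the generic point of the special fiber of an auxiliary base. We return to $R$ along a curve drawn on a relative surface; relative surfaces also appear in [Li]. The second property is replaced by Lemma 4.2.

Section 2 fixes notation and recalls patching. Section 3 contains the cancellation argument, and Section 4 treats torsors over $\mathbb P^1_R$. The theorem is proved for smooth affine models in Section 5, and in general in Section 6. Section 7 gives the examples.

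## 2 Torsors with a rational section

In §§2–5, $\kappa$ is not assumed to be perfect.

Call a smooth affine group $G$ over a field *admissible* if $G^\circ$ is an extension of a reductive group, always denoted $L$, by a split unipotent group. This is automatic over a perfect field. It is preserved by field extensions, and it descends along separable algebraic ones [CGP, Theorem B.3.4]. A group scheme over a DVR of characteristic 0 *satisfies* $(*)$ if it is smooth and affine, with connected generic fiber and admissible special fiber.

**2.1 Germs and degree** Let $G$ be admissible over a field $k$. Let $(\mathcal E,s)$ be a $G$-torsor with a rational section over a normal integral $k$-scheme. Since $\mathcal E/G^\circ$ is finite étale, $s$ determines a reduction of $\mathcal E$ to $G^\circ$.

*Over a DVR, this reduction is trivial.* Indeed, the associated $L$-torsor is trivial by [Gu], and torsors under split unipotent groups are trivial over affine schemes.

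On a smooth curve, let $\widehat{\mathcal O}_z$ be the completed local ring at a closed point $z$, and $\widehat{\mathcal K}_z$ its fraction field. The *germ* of $(\mathcal E,s)$ at $z$ is the coset $gG(\widehat{\mathcal O}_z)$, where $g\in G^\circ(\widehat{\mathcal K}_z)$ is such that $sg$ is regular. By formal patching, every finite family of germs comes from a unique pair $(\mathcal E,s)$ with $s$ regular elsewhere.

A pair $(\mathcal E,s)$ over $\mathbb P^1_k$ has *degree zero* if every character $\chi$ of $G^\circ_{\bar k}$ gives a line bundle of degree zero. Equivalently, $\sum\operatorname{ord}_z\chi(g_z)=0$, where $z$ runs over the geometric points and $g_z$ represents the germ at $z$.

**2.2 Patching** Let $\varpi:X'\to X$ be an étale morphism of noetherian schemes. Let $Z\subset X$ be closed with $\varpi^{-1}(Z)\simeq Z$, and let $G$ be a smooth affine $X$-group. Pullback is an equivalence from $G$-torsors over $X$ with a section off $Z$ to $G$-torsors over $X'$ with a section off $\varpi^{-1}(Z)$. This is the usual Nisnevich patching; cf. [FP], [ČF].

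Let $R$ be a noetherian local ring with residue field $k$. Let $C$ be a smooth affine $R$-curve, and $Z\subset C$ a closed subscheme finite over $R$. Call $\tau:C\to\mathbb A^1_R$ a *coordinate along $Z$* if it is étale at the closed points of $Z$ and injective on $Z(\bar k)$.

By Nakayama's lemma, such a $\tau$ embeds $Z$. After shrinking $C$ around $Z$ we have $\tau^{-1}\tau(Z)=Z$. So, for a smooth affine $R$-group, a torsor over $C$ with a section off $Z$ can be *transported* to a torsor over $\mathbb P^1_R$ with a section off $\tau(Z)$.

Let $S\subset\mathbb A^1_k$ be a finite set of closed points. If $k$ is infinite, there is a coordinate with $\tau(Z)\cap S=\emptyset$: lift a general affine-linear combination of generators of $\mathcal O(C_k)$. If $k$ is finite, there is one whenever the closed points of $Z$ can be matched with distinct closed points of $\mathbb A^1_k\smallsetminus S$ of the same degrees. Indeed, we can prescribe $\tau$ to first order at these points.

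**2.3 Twisted forms** A smooth affine group $A$ over a DVR admits a closed embedding in $\Gamma=\mathrm{GL}_n\times\mathbb G_m$ such that $Q=\Gamma/A$ is a quasi-affine scheme [PR, Proposition 1.3]. The scheme $Q$ is smooth, with irreducible fibers. A sufficiently large finitely generated subrepresentation of $\mathcal O(Q)$ identifies $Q$ with a locally closed orbit $\Gamma v$ in a representation $V$.

Suppose that the $O$-group $A$ acts on $H$. Let $G_Q$ be the twist of $H$ by the torsor $\Gamma\to Q$. For an $A$-torsor $P\to X$, put $I_P=(P\times\Gamma)/A$. This is a $\Gamma$-torsor over $X$, and it maps to $Q$. Over $I_P$, the twist of $H$ by $P$ is the pullback of $G_Q$. After the base change $\Gamma\to Q$, the map $I_P\to Q$ becomes the projection $P\times\Gamma\to\Gamma$. Hence:

(i) If $X$ is smooth over $O$, then $I_P\to Q$ is smooth. A subset of $X$ which is nowhere dense in each fiber over $O$ has preimage nowhere dense in each fiber over $Q$.

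(ii) If $X=\operatorname{Spec}R$ is local and $\pi\in\mathfrak m$, then $I_P\simeq\Gamma_R$ is open in an affine space over $R$. Its closed fiber maps onto $Q_\kappa$.

## 3 Cancelling singularities over a DVR

In this section, $\Lambda$ is a DVR of characteristic 0, with uniformizer $\pi$, fraction field $F$ and residue field $k$. The completions are $\widehat\Lambda$ and $\widehat F$. Let $G$ be a $\Lambda$-group satisfying $(*)$. As in 2.3, write $\Gamma/G=Q=\Gamma v\subset V$, and let $\overline Q$ be the schematic closure of $Q$ in $V$.

We begin with a form of Newton's method, in the spirit of Tougeron and Elkik [El].

**3.1 Lemma** *Let $(D,\mathfrak n)$ be a complete noetherian local $\Lambda$-algebra. Let $\varphi\in\overline Q(D)$ map the punctured spectrum into $Q$. There is an $r$ with the following property. If $N>4r$, $\varphi'\in\overline Q(D)$ and $\varphi'\equiv\varphi \bmod \mathfrak n^N$, then $\gamma\varphi'=\varphi$ for some $\gamma\in\Gamma(D)$ with $\gamma\equiv1\bmod\mathfrak n^{N-2r}$.*

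PROOF. Let $J:V_D\to D^m$ be the Jacobian at $\varphi$ of a system of equations for $\overline Q$. Put $T=\ker J$ and $T_0=(\operatorname{Lie}\Gamma)_D\cdot\varphi\subset T$. Since $\Gamma\to Q$ is smooth, $T/T_0$ has finite length. Choose $r$ such that $\mathfrak n^rT\subset T_0$, and such that $r$ is an Artin–Rees constant for both $T\subset V_D$ and $\operatorname{im}J\subset D^m$.

Put $\delta=\varphi'-\varphi$. Taylor's formula gives $J\delta\equiv0\bmod\mathfrak n^{2N}$. Therefore $\delta=\delta_1+\delta_2$, with $\delta_2\in\mathfrak n^{2N-r}V_D$ and
$$\delta_1\in T\cap\mathfrak n^NV_D\subset\mathfrak n^{N-2r}T_0 .$$
Write $\delta_1=X\varphi$ with $X\equiv0\bmod\mathfrak n^{N-2r}$. Then $(1+X)^{-1}\varphi'\equiv\varphi\bmod\mathfrak n^{2N-4r}$. As $2N-4r>N$, we may iterate and pass to the limit. ∎

For a monic polynomial $h$ and a polynomial $\alpha$, let $h_\alpha$ be the characteristic polynomial of multiplication by $\alpha$ modulo $h$. Its roots are the $\alpha(z)$, where $z$ runs over the roots of $h$.

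**3.2 Proposition** *Let $h,w\in\Lambda[t]$, with $h$ monic and $w\not\equiv0\bmod\pi$. Let $\mathcal E$ be a $G$-torsor over $\Lambda[t][1/w]$, with a section $s$ off $V(h)$. Put $\alpha=t+cw^N$. Then for all large $N$, and all $c\in\Lambda$ outside finitely many residue classes, there is a $G$-torsor $\mathcal E'$ over $\mathbb P^1_\Lambda$, with a section $s'$ off $V(hh_\alpha)$, such that*

(i) *$(\mathcal E',s')\simeq(\mathcal E,s)$ over $\Lambda[t][1/wh_\alpha]$;*

(ii) *the special fiber of $(\mathcal E',s')$ has degree zero.*

PROOF. Remove from $h$ its repeated factors and the factors which divide $w$. This does not change the set $V(h)\smallsetminus V(w)$. So we may assume that $h$ is separable and prime to $w$ over $F$. Then $(\mathcal E,s)$ has a germ at each closed point $z$ of $V(h)_F$. Fix a representative $g_z$ of it.

Call a closed point $y$ of $V(h)_k$ *inner* if $w(y)\ne0$, and *outer* otherwise. The outer points are those where $\mathcal E$ is not given. For any closed point $y$ of $\mathbb A^1_k$, let $(D_y,\mathfrak n_y)$ be the completed local ring of $\mathbb A^1_\Lambda$ at $y$.

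*Step 1: the choice of $\alpha$.* Let $N\geqslant2$. For $c$ outside finitely many residue classes, including 0, the following hold:

- $\alpha$ is étale along $V(h)$ and injective on $V(h)(\bar k)$;
- $\alpha$ maps no inner point into $V(h)$.

So $\alpha$ embeds $V(h)$ in $\mathbb A^1_\Lambda$, and it induces isomorphisms $\alpha_*:D_y\to D_{\alpha(y)}$. At an outer point, $\alpha(y)=y$ and $\alpha_*\equiv\mathrm{id}\bmod\mathfrak n_y^N$.

If a root $z$ of $h$ specializes to an outer point, then $\alpha(z)-z$ is non-zero and tends to 0 as $N$ grows. Hence $\Phi=hh_\alpha$ is separable for large $N$.

Consider families $\eta$ of germs at the points of $V(\Phi)_{\widehat F}$. Call $\eta$ *balanced* if there are elements $g_y\in G(D_y[1/\Phi])$, one for each point $y$ of $V(\Phi)_k$, such that

- $g_y$ represents $\eta$ at every point specializing to $y$;
- the reductions $\bar g_y$ modulo $\pi$ lie in $G_k^\circ$, and they form a family of germs of degree zero.

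It suffices to find a balanced $\eta$ which is defined over $F$ and agrees with $(g_z)$ on $V(h)$. Indeed, $\eta$ defines a torsor over $\mathbb P^1_F$, which we glue to the trivial torsor over $\mathbb P^1_\Lambda\smallsetminus V(\Phi)$. The result is defined off the points $y$, and is trivial on the punctured spectrum of each $D_y$. The direct image of its affine algebra commutes with flat base change, so it defines a torsor $\mathcal E'$ over $\mathbb P^1_\Lambda$. Property (i) holds off finitely many points of codimension two, hence everywhere. Property (ii) is part of the definition.

*Step 2: a balanced family over $\widehat F$.* Let $y$ be inner. By 2.1 and Hensel's lemma, $\mathcal E$ has a section $sg_y$ over $D_y$, with $g_y\in G(D_y[1/h])$ and $\bar g_y\in G^\circ_k$. Put
$$g_{\alpha(y)}=\alpha_*(g_y^{-1}).$$
The contributions of $y$ and $\alpha(y)$ to the degree cancel.

Let $y$ be outer. The germs $g_z$ define a torsor, with a section off $V(h)$, over the punctured spectrum of $D_y$. The induced $\Gamma$-torsor is trivial, since $D_y$ is regular of dimension two. So there is a $\psi\in\Gamma(D_y[1/h])$ such that $\psi g_z$ is regular at each $z$ specializing to $y$. The point $\varphi=\psi v$ maps the punctured spectrum into $Q$, and therefore lies in $\overline Q(D_y)$. Neither $\psi$ nor $\varphi$ depends on $\alpha$.

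For large $N$, Lemma 3.1 gives $\gamma\equiv1\bmod\mathfrak n_y^{N-2r}$ with $\gamma\cdot\alpha_*\varphi=\varphi$. Put
$$g_y=\psi^{-1}\,\gamma\,\alpha_*(\psi).$$
This element fixes $v$, so it lies in $G(D_y[1/\Phi])$. It has three properties.

- At a root $z$ of $h$, the element $\psi g_y$ is regular. So $g_y$ represents the given germ.
- At $\alpha(z)$, both $\psi^{-1}\gamma$ and $\alpha_*(\psi g_z)$ are regular. So $g_y\in G(\widehat{\mathcal O}_{\alpha(z)})\cdot\alpha_*(g_z^{-1})$.
- As $N$ grows, $\bar g_y$ tends to 1, uniformly in $c$. So for large $N$ it lies in $G^\circ_k(D_y/\pi)$, and contributes nothing to the degree.

We have obtained a balanced family $\eta$ which agrees with $(g_z)$ on $V(h)$. At each point of $V(h_\alpha)_{\widehat F}$, its germ is a left translate, by a regular element, of the $F$-rational germ $\alpha_*(g_z^{-1})$.

*Step 3: two operations on balanced families.* Write $G_F=U\rtimes M$, with $U$ unipotent and $M$ reductive. Choose $n$ so that regular elements congruent to 1 modulo $\Phi^n$ fix all the germs of $\eta$.

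(A) If $b\in G(\widehat F[t]/\Phi^n)$ is close enough to 1, then $b\eta$ is balanced. Indeed, $b$ lies in $G(\widehat\Lambda[t]/\Phi^n)$ and is trivial modulo $\pi$. By smoothness it lifts to $b_y\in G(D_y)$, and we replace $g_y$ by $b_yg_y$.

(B) Fix $e\geqslant0$. If the coefficients of $X\in\operatorname{Lie}U\otimes\widehat F[t]$ are small enough, then $\exp(X/\Phi^e)\,\eta$ is balanced. Indeed, $\exp(X/\Phi^e)$ then lies in $G(\widehat\Lambda[t][1/\Phi])$ and is trivial modulo $\pi$.

*Step 4: descent to $F$.* We apply (A) and then (B), at all points of $V(h_\alpha)_F$ simultaneously, without changing the germs on $V(h)$. Let $l[\![x]\!]$ be the completed local ring at one of these points, and write $l\otimes_F\widehat F=\prod l_\nu$. The germs of $\eta$ are represented by $a_\nu g$, with $a_\nu\in G(l_\nu[\![x]\!])$ and $g\in G(l(\!(x)\!))$.

Let $M_n$ be the $l$-group with points $M(l[x]/x^n)$. Enlarge $n$ so that $M_n$ acts on the orbit of the $M$-germ of $g$, and let $S\subset M_n$ be the stabilizer of that germ. By the Cartan decomposition over $\bar l$, the image $P$ of $S$ in $M$ is parabolic.

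The variety $M/P$ satisfies weak approximation, and its rational points lift to $M$. The kernels of $M_n\to M$ and $S\to P$ are unipotent in characteristic 0. It follows that
$$M_n(l)\cdot\prod S(l_\nu)\quad\text{is dense in}\quad\prod M_n(l_\nu).$$
Hence an operation (A) makes the $M$-germs rational. The germs of $\eta$ are now represented by $u_\nu m$, with $u_\nu\in U(l_\nu(\!(x)\!))$ and $m\in M(l(\!(x)\!))$.

Choose $u\in U(l(\!(x)\!))$ such that $\log u$ has a pole no worse than those of the $\log u_\nu$, and approximates each of them up to a high power of $x$. By the Campbell–Hausdorff formula, the $\log(uu_\nu^{-1})$ have poles of bounded order $e$. Any prescribed finite number of their coefficients can be made arbitrarily small.

By the Chinese remainder theorem, there is a small $X$ such that $X/\Phi^e$ agrees to high order with these logarithms on $V(h_\alpha)$, and with 0 on $V(h)$. Operation (B) replaces each $u_\nu m$ by $um$. The resulting family is defined over $F$. ∎

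## 4 Torsors over the projective line

In this section, $H$ is an $O$-group satisfying $(*)$, and $A$ is a smooth affine $O$-group acting on it. The ring $(R,\mathfrak m,k)$ is a noetherian local $O$-algebra with $\pi\in\mathfrak m$, and $G$ is the twist of $H_R$ by an $A$-torsor. The reductive quotient of $H_\kappa^\circ$ twists to a reductive quotient $L$ of $G^\circ_{R/\pi}$.

The first lemma goes back to Harder [Ha]; see also [Gu, §2].

**4.1 Lemma** *Let $G'$ be a connected affine group over a discretely valued field $F$ of characteristic 0. The closure of $G'(F)$ in $G'(\widehat F)$ contains every unipotent element.*

PROOF. By a Levi decomposition, we may assume that $G'$ is reductive. Let $d$ be a common multiple of the degrees of the splitting fields of its maximal $F$-tori. For such a torus $T$, taking norms from the splitting field shows that the closure contains the $d$-th powers in $T(\widehat F)$.

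The variety of maximal tori is smooth and rational. So every maximal $\widehat F$-torus is conjugate to an $F$-torus by an element arbitrarily close to 1. Since semisimple elements are dense, the closure contains all $d$-th powers. A unipotent element is a $d$-th power. ∎

**4.2 Lemma** *There are a finite étale cover $R\to R'$, a splitting of $L_{R'/\pi}$ with root homomorphisms $u_a$, a polynomial $\omega\in R'[t]$ having a unit coefficient, and elements*
$$v_a(t)\in G(R'[t][1/\omega]),$$
*such that the reduction of $v_a(t)$ modulo $\pi$ lies in $G^\circ$ and has image $u_a(t)$ in $L$.*

PROOF. We first treat the group $G_Q$ of 2.3, over the local ring of $Q$ at the generic point of $Q_\kappa$. Pass to a finite unramified local extension $\Lambda$, with residue field $k'$, over which a maximal torus of the special fiber splits.

For a root $a$, choose a cocharacter $\lambda$ of this torus with $\langle a,\lambda\rangle>0$. It lifts to $\widehat\Lambda$ [SGA3, Exp. XI, 4.2]. The lift defines a smooth subgroup $U(\lambda)$ over $\widehat\Lambda$ with unipotent fibers. Its special fiber maps onto the corresponding subgroup of $L$, with split unipotent kernel [CGP, 2.1.8–2.1.10].

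So $u_a(t)$ lifts to $U(\lambda)(k'(t))$, and then to a point of $U(\lambda)$ over the completion of $\Lambda[t]_{(\pi)}$. By Lemma 4.1, this point is congruent modulo $\pi$ to an element $v_a\in G_Q(\Lambda[t]_{(\pi)})$.

Spreading out, we obtain the required data over a finite étale cover $Q'$ of an open subset $Q^0\subset Q$ meeting $Q_\kappa$. By 2.3 (ii), there is a finite étale cover $R_1$ of $R$ and an $R_1$-point of $I_P$ mapping into $Q^0$. Take $\operatorname{Spec}R'=\operatorname{Spec}R_1\times_{Q^0}Q'$. ∎

For reductive groups, the next result is due to Fedorov–Panin [FP], Panin–Stavrova and Česnavičius–Fedorov; see [ČF]. We follow their method of correcting the closed fiber at an auxiliary point.

**4.3 Proposition** *Let $\mathcal E$ be a $G$-torsor over $\mathbb P^1_R$, with a section $s$ off an $R$-finite closed subscheme $Z\subset\mathbb A^1_R$. If its closed fiber has degree zero, then $\mathcal E|_{t=0}$ is trivial.*

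PROOF. Suppose first that the $L$-torsor attached to the closed fiber is trivial. Then the closed fiber itself is trivial, because $H^1(\mathbb P^1_k,\mathcal O)=0$. By the same vanishing and formal GAGA, $\mathcal E$ has a section over $\mathbb P^1_{\widehat R}$ which agrees with $s$ at $\infty$. Since $G$ is affine, such a section is unique after any base change. It therefore descends to $R$, and $\mathcal E$ is trivial.

We reduce to this case without changing $\mathcal E|_{t=0}$.

*An auxiliary divisor.* Take $R'$ as in Lemma 4.2, enlarged so that its residue fields have more than $2\deg\omega$ elements. For a semilocal $R'$-algebra $D$ whose closed points lie over closed points of $R'$, and for $b\in D$, there is then a $c\in D$ such that $\omega(c)$ and $\omega(b+c)$ are units. Hence
$$v_a(b+c)\,v_a(c)^{-1}\in G(D)\quad\text{lifts}\quad u_a(b).\tag{1}$$

Fix a closed point of $R'$, with residue field $k'$. Choose $e\in R'$ equal to 1 at this point and to 0 at the other closed points. Choose $c\in R'$ with $\omega(c)$ a unit. Let $Z_1\subset\mathbb P^1_{R'}$ be the complement of $\operatorname{Spec}R'[t][1/\omega(et+c)]$. It is finite over $R$. Let $D$ be the semilocal ring of $\mathbb P^1_{R'}$ along $Z_1$, and let $y_1\in Z_1$ be the point $\infty$ over $k'$. Then
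$$v_a(et+c)\,v_a(c)^{-1}\tag{2}$$
is regular off $Z_1$. Its image in $L$ is $u_a(t)$ over $k'$, and is 1 over the other residue fields of $R'$.

*Placing the divisor.* The $L$-torsor attached to the closed fiber of $\mathcal E$ is Zariski-locally trivial. It is therefore induced from $\mathcal O(1)$ by a cocharacter $\lambda$ of $L_k$ [Gi, Théorème 3.8]. Since the degree is zero, some multiple $\mu=d\lambda$, with $d\geqslant1$, lifts to the simply connected cover $L^{\rm sc}$ of the derived group.

Put $m=[k':k]$, and pull $(\mathcal E,s,Z)$ back by $t\mapsto t^{dm}$. Choose a coordinate $\tau$ along $Z_1$ such that $\tau(Z_1)$ misses $Z\cup\{0\}$. This is possible by 2.2 if $k$ is infinite.

If $k$ is finite, we first tensor $R'$ with a local finite étale $R$-algebra of large prime degree $n$. The number of closed points of $Z_1$ does not change, and their degrees are multiplied by $n$. The number of points to be avoided grows linearly in $n$, whereas the number of available points grows exponentially. So 2.2 applies again.

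*The correction.* Put $y=\tau(y_1)$. We identify $\widehat{\mathcal O}_y$ with $k'[\![x]\!]$, where $x$ is the inverse of the coordinate on $\mathbb P^1_{k'}$. The $L$-torsor is now induced by $\mu$ from $\mathcal O(m)\simeq\mathcal O(y)$. So it has a section $\sigma$ off $y$, and at $y$ we have $\sigma=s\,\ell\,\mu(x)^{\pm1}$ with $\ell\in L(k'[\![x]\!])$. It becomes trivial if we insert at $y$ the germ
$$\varepsilon=\ell\,\mu(x)^{\pm1}\ell^{-1}\in L^{\rm sc}(k'(\!(x)\!)).$$

Consider the elements $u_{-a}(1)$, for $a$ a simple root, and $u_\theta(x^{-1})$, for $\theta$ a highest root. They represent the Iwahori double cosets of the simple affine reflections. Multiplying them along reduced words, we represent every Iwahori double coset. So we may replace $\varepsilon$ by $\varepsilon_1\varepsilon_2$, where $\varepsilon_2$ is a word in these elements and $\varepsilon_1\in L^{\rm sc}(k'[\![x]\!])$. The element $\varepsilon_1$ is a product of root elements, and it matters only modulo a power of $x$.

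Lift the regular factors by (1), and the factors $u_\theta(x^{-1})$ by (2). We obtain $g\in G(\operatorname{Spec}D\smallsetminus Z_1)$. On the closed fiber, its $L$-germ is $\varepsilon$ at $y_1$ and is trivial elsewhere.

Transport the trivial torsor with the section $g^{-1}$ by $\tau$, and glue it to $\mathcal E$ by means of $s$. The new torsor is unchanged along $t=0$, and the $L$-torsor attached to its closed fiber is trivial. ∎

Write $R(u)=R[u]_{\mathfrak mR[u]}$. The following argument is Panin's device for finite residue fields [Pa].

**4.4 Corollary** *A $G$-torsor $E$ over $R$ which has a section over $R(u)$ is trivial.*

PROOF. If $k$ is infinite, specialize $u$. Let $k$ be finite. The constant torsor $E$ over $\mathbb P^1_R$ has a section off an $R$-finite subscheme $Z$. We may assume that $Z$ contains the zero section. Let $D$ be the semilocal ring along $Z$.

Choose a monic $f\in D[y]$ of large degree $n$ as follows. On the zero section it is $yf_0(y)$, with $f_0$ irreducible modulo $\mathfrak m$. At the other closed points it is irreducible. Then $D'=D[y]/f$ is finite étale over $D$, and the zero section lifts to it.

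One closed point of $D'$ is rational. The others are bounded in number and have degree at least $n-1$. So there is a coordinate along the preimage of $Z$, and we may assume that it vanishes on the lifted section. Transport gives a torsor as in Proposition 4.3 which restricts to $E$ at 0. Its degrees are $n$ times those of a constant torsor, so they vanish. ∎

## 5 Smooth affine models

**5.1 Theorem** *Let $H$ satisfy $(*)$, and let a smooth affine $O$-group $A$ act on $H$. Let $R$ be the local ring of a smooth $O$-scheme $X$ at a point of $X_\kappa$, and let $G$ be the twist of $H_R$ by an $A$-torsor $P$. Then every $G$-torsor $E$ over $R$ which has a section over $R_{(\pi)}$ is trivial.*

We need a relative form of the presentation lemma of [GL] and [ČF, §2].

**5.2 Lemma** *Assume that $\kappa$ is infinite. Let $X'\to S$ be a smooth morphism, of relative dimension $e$, between affine $O$-schemes of finite type. Let $Y\subset X'$ be closed and nowhere dense in each fiber, and let $x\in Y_\kappa$. Put $B=\mathbb A^{e-1}_S$. After shrinking $X'$ around $x$, there are $h,w\in\mathcal O(B)[t]$ with $h$ monic, an étale $S$-morphism*
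$$\varpi:X'\to W=\mathbb A^1_B\smallsetminus V(w),$$
*and a closed subscheme $Z\subset W\cap V(h)$, such that $\varpi^{-1}(Z)=Y\simeq Z$.*

PROOF. Embed $X'$ in an affine space over $S$. A general linear projection to $B$, with coefficients in $O$, is smooth at $x$ and quasi-finite on $Y$ at $x$. Shrink $X'$ so that both properties hold everywhere. By Zariski's main theorem, $Y$ is open in a finite $B$-scheme $\overline Y$.

Consider the pairs of functions on $X'$ and on $\overline Y$ which agree on $Y$. Every function on $\overline Y$ occurs in such a pair. Let $b$ be a pair which vanishes on $\overline Y\smallsetminus Y$ but not at $x$. For each function $f$ on $X'$, the function $b^jf$ occurs in a pair for large $j$.

Hence a general $O$-linear combination $t$ of sufficiently many pairs has two properties. It is étale on $X'$ at $x$. It also separates a geometric point above $x$ from the other points of its geometric fiber in $\overline Y\to B$.

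By Nakayama's lemma, $t:\overline Y\to\mathbb A^1_B$ is a closed immersion over a principal open neighborhood $W$ of $t(x)$. Shrink $W$ so that its preimage in $\overline Y$ lies in $Y$ and in the étale locus of $t$. Let $Z$ be the image of this preimage.

Replace $X'$ by the étale locus of $t$ over $W$. Then $Y$ is open and closed in $t^{-1}(Z)$, and we remove its complement there. Finally, let $h$ be a monic equation for $t\in\mathcal O(\overline Y)$ over $\mathcal O(B)$. ∎

**5.3 Proof of Theorem 5.1** By Corollary 4.4, we may replace $O$ and $R$ by $O(u)$ and $R(u)$. So assume that $\kappa$ is infinite. After shrinking $X$, the torsors $P$ and $E$ are defined over $X$, and $E$ has a section off a closed subset $Y$ which is nowhere dense in each fiber. We may assume that $Y$ contains the closed point of $R$.

*Passage to an affine line.* Choose an $R$-point of the $\Gamma$-torsor $I_P\to X$. By 2.3 (i), Lemma 5.2 applies to $I_P\to Q$ and the preimage of $Y$, near the image of the closed point. Together with patching, it gives

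- an affine open $B\subset Q\times\mathbb A^{e-1}$, and polynomials $h,w$ over $B$;
- a $G_Q$-torsor $\mathcal E$ over $W=\mathbb A^1_B\smallsetminus V(w)$, with a section off $V(h)$;
- a point $(b_0,t_0)\in W(R)$ along which $\mathcal E$ pulls back to $E$.

Apply Proposition 3.2 over the local ring $\Lambda$ of $B$ at the generic point of $B_\kappa$. We take $c\in O$, so that $h_\alpha\in\mathcal O(B)[t]$. We can also arrange that $h_\alpha(b_0,t_0)$ is a unit. Indeed, let $z\in\bar k$ be a root of $h$ at the closed point of $b_0$. If $w(z)=0$, then $z+cw(z)^N=z\neq t_0$. Otherwise, $z+cw(z)^N=t_0$ holds for at most one residue class of $c$.

Put $\Phi=hh_\alpha$. The torsor $\mathcal E'$ spreads out to $\mathbb P^1_{B^0}$, for an open subset $B^0\subset B$ meeting $B_\kappa$. Its fibers over $B^0_\kappa$ have degree zero. After shrinking $B^0$, we can glue $\mathcal E$, $\mathcal E'$ and the trivial torsor. We obtain a torsor $\mathcal F$, with a section off $V(\Phi)$, over
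$$\mathcal D=(W\smallsetminus V(h_\alpha))\ \cup\ \mathbb P^1_{B^0}\ \cup\ (\mathbb P^1_B\smallsetminus V(\Phi)).$$

*Passage to a surface.* Let $I=(I_P)_R\times\mathbb A^{e-1}$. It is open in an affine space over $R$, and the pullback of $G_Q$ to $I$ is the constant group $G$. By construction, $b_0$ lifts to $I(R)$. By 2.3 (ii), some other point of $I(R)$ maps into $B^0$.

Join these two points by a line with parameter $u$, the first point being $u=0$. For some $a\in R[u]$ with $a(0)$ a unit, the curve $C=\operatorname{Spec}R[u][1/a]$ maps into $I$ and then into $B$. The preimage $C^0$ of $B^0$ meets the closed fiber.

Pull $\mathcal D$ and $\mathcal F$ back to $\mathbb P^1_C$. Now $\mathcal F$ is a $G$-torsor, and it restricts to $E$ at $(0,t_0)$. Write
$$\Phi=t^d+\sum_{i=1}^d c_it^{d-i},\qquad c_i\in R[u][1/a].$$

*A curve on the surface.* Let $\Sigma=\mathbb P^1_k\smallsetminus(C^0\cup\{0\})$. This is a finite set containing $\infty$. Choose $b\in R[u]$ such that $b(0)$ is a unit, $b$ vanishes on $\Sigma\smallsetminus\{\infty\}$, and $bc_i\in R[u]$ for all $i$. For large $j$, the function
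$$\phi=t_0+u^j/b^2$$
defines a morphism $\mathbb P^1_R\to\mathbb P^1_R$ with $\phi(0)=t_0$. The functions $\phi^{-1}$ and $c_i\phi^{-i}$ are regular at every point of $\Sigma$, and they vanish there. So $\Phi(u,\phi)/\phi^d$ is a unit near $\Sigma$.

Let $Z_\phi\subset C$ be the locus where $(u,\phi(u))\in V(\Phi)$. Let $C_1\subset C$ be the open locus where $(u,\phi(u))\in\mathcal D$. The closure of $Z_\phi$ in $\mathbb P^1_R$ misses $\Sigma$. It is therefore finite over $R$, and its closed points lie in $C^0\cup\{0\}\subset C_1$. Hence this closure is contained in $C_1$, and equals $Z_\phi$.

Pull $\mathcal F$ back to $C_1$, and glue it to the trivial torsor over $\mathbb P^1_R\smallsetminus Z_\phi$. We obtain a torsor over $\mathbb P^1_R$ which has a section off $Z_\phi$ and restricts to $E$ at 0.

*The degree.* We work over $\bar k$. Let $\chi$ be a character of $G^\circ_{\bar k}$. On $\mathcal D$, the section of the line bundle attached to $\chi$ has the same divisor as a function $\rho=\prod\Phi_i^{n_i}$, where the $\Phi_i$ are the monic irreducible factors of $\Phi$. The fibers over $C^0$ have degree zero, so $\sum n_i\deg\Phi_i=0$.

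Each $\Phi_i(u,\phi)/\phi^{\deg\Phi_i}$ is a unit on $\Sigma$, because the roots of $\Phi$, divided by $\phi$, have positive valuation there. So $\rho(u,\phi)$ is a unit on $\Sigma$. The divisor of our section over $\mathbb P^1_{\bar k}$ is therefore that of the rational function $\rho(u,\phi)$, and has degree zero. By Proposition 4.3, $E$ is trivial. ∎

## 6 Proof of Theorem 1.2

From now on, $\kappa$ is perfect. A model $H$ has a group smoothening $\widehat H\to H$ ([BLR, 7.1, Theorem 5]; cf. [PY, 3.2]). This is an affine morphism of finite type. It is an isomorphism on generic fibers, and is bijective on points with values in the completed strict henselization $\widetilde O$ of $O$.

The usual construction of $\widehat H$ uses centers which can be smaller than the reduced special fiber. We need to know that the reduced special fibers suffice.

**6.1 Lemma** *Put $H_0=H$, and let $H_{i+1}$ be the dilatation of $H_i$ along $(H_{i,\kappa})_{\rm red}$. Then $H_i=\widehat H$ for large $i$.*

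PROOF. As $\widehat H_\kappa$ is reduced, $\widehat H$ maps to each $H_i$. Over an affine open subset of $H$, we obtain rings
$$\mathcal A_0\subset\mathcal A_1\subset\dots\subset\widehat{\mathcal A}\subset\mathcal A_0[1/\pi].$$
Let $\mathcal A=\bigcup\mathcal A_i$. Since $\widehat{\mathcal A}$ is finitely generated, it suffices to show that $\mathcal A=\widehat{\mathcal A}$. This follows if $\mathcal A\cap\pi\widehat{\mathcal A}=\pi\mathcal A$.

The limit of the $H_{i,\kappa}$ is also the limit of the smooth groups $(H_{i,\kappa})_{\rm red}$. Passing to stable images, we see that it is a limit of smooth groups with surjective transition maps. So $\mathcal A/\pi$ is an increasing union of smooth $\kappa$-algebras, and its $\bar\kappa$-points are schematically dense.

In particular, the cotangent complex of $\mathcal A/\pi$ is a flat module in degree 0. As $\mathcal A$ is flat over $O$, there is no obstruction to lifting a $\bar\kappa$-point of $\mathcal A$ to an $\widetilde O$-point. This lift is a point of $\widehat H$. So an element of $\mathcal A\cap\pi\widehat{\mathcal A}$ vanishes at every $\bar\kappa$-point, and lies in $\pi\mathcal A$. ∎

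**6.2 Proof of Theorem 1.2** It suffices to prove (c). The map $O\to R$ is flat with geometrically regular fibers. By Popescu's theorem [SP, Tag 07GC], we may assume that $R$ is a local ring of a smooth $O$-scheme $X$. We may also assume that the torsor $E$ is defined over $X$, with a section $s$ over an open subset which is dense in each fiber.

*Reduction to smooth $H$.* Since $A$ is smooth, it preserves $(H_\kappa)_{\rm red}$ and acts on the dilatation $H_1$. The quotient of $E_\kappa$ by the twist of $(H_\kappa)_{\rm red}$ is finite over the normal scheme $X_\kappa$. So the rational section of it given by $s$ is regular. This section defines a reduction $E'\subset E_\kappa$.

Dilatation commutes with flat base change. Hence the dilatation of $E$ along $E'$ is a torsor under the twist of $H_1$. It maps to $E$, and $s$ lifts to it. By Lemma 6.1, finitely many such steps make $H$ smooth.

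*Reduction to affine $H$.* Let $N$ be the schematic closure in $H$ of the largest connected affine subgroup of $H_K$. It is normal and $A$-stable. It is affine by Raynaud's theorem that a model with affine generic fiber is affine [PY, Proposition 3.1].

The quotient $H/N$ is a smooth model [An, Théorème 4.C]. Its generic fiber is proper by Chevalley's theorem. Étale-locally on $X$, the section $s$ gives a rational map to $H/N$ which is defined in codimension one. By Weil's extension theorem [BLR, 4.4, Theorem 1], this map is defined everywhere.

So $E$ reduces to a torsor under the twist of $N$, and this reduction contains $s$. Applying the first reduction to $N$, we may assume that $H$ satisfies $(*)$.

*Reduction to affine $A$.* The largest anti-affine subgroup of $A_K$ is normal, has affine quotient, and acts trivially on the affine scheme $H_K$ [Br]. Its schematic closure acts trivially on $H$. The quotient of $A$ by this closure is smooth, and is affine by Raynaud's theorem. We replace $A$ by this quotient and apply Theorem 5.1. ∎

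**6.3 Proofs of the corollaries** For Corollary 1.3, apply Theorem 1.2 (a) at the closed points of $X$, with $O=\mathbb Z_{(p)}$.

For Corollary 1.4, let $\Gamma_n$ be the principal congruence subgroup scheme of $H$ of level $n$ [PY, 7.2–7.4]. Its points in a flat $O$-algebra $D$ form the kernel of $H(D)\to H(D/\pi^n)$. Since $H$ is smooth, the lifts of the given element form a $\Gamma_n$-torsor on the étale site of $R$. Apply Theorem 1.2 (a) to this torsor.

For Corollary 1.5, take the schematic closures of the generic fibers of the stabilizer of $v$ and of the transporter from $v$ to $v'$. These closures commute with flat base change, so the second is a torsor under the first. It has a section over $R_{(\pi)}$, and Theorem 1.2 (a) applies. ∎

## 7 Examples

**7.1 The ring $R_{(\pi)}$ cannot be replaced by $\operatorname{Frac}R$** This fails already for $R=O$ and a quasi-reductive group. Suppose that $\pi^2\mid2$, and consider
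$$q_0=-x^2+\pi^2yz,\qquad q=-x^2-\pi y^2+\pi^2yz.$$
By [PY, 10.7 (ii)], these forms are not isometric over $O$, but they become so over $O[\sqrt\pi]$, by a substitution of determinant 1. They are also isometric over $K$, by $z\mapsto z-y/\pi$. So $q$ defines a non-trivial torsor, with a $K$-point, under the quasi-reductive model of $\mathrm{SO}_3$ attached to $q_0$.

**7.2 The ring $R$ must be unramified** Let $\kappa$ have characteristic $p$. For an element $f$ of a ring, let $\mathbb G^{(f)}$ be the smooth affine group with coordinate $y$, with $1+fy$ inverted, and with law $y+y'+fyy'$. The homomorphism
$$\mathbb G_m\times\mathbb G^{(f)}\to\mathbb G_m,\qquad(x,y)\mapsto x^p(1+fy),$$
is surjective on fibers, hence flat. Its kernel $H_f$ is flat, and its fiber over a unit $u$ is an $H_f$-torsor. Over a local ring, this torsor is trivial if and only if $u$ is a $p$-th power modulo $f$.

Take $f=\pi$, so that $H_\pi$ is a model of $\mathbb G_m$. Take
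$$R=O[\![a,b]\!]/(\pi-a^p+b^{p+1}),\qquad u=1+b.$$
The ring $R$ is regular, and $R/\pi=\kappa[\![\tau^p,\tau^{p+1}]\!]$ with $b=\tau^p$. The element $u=(1+\tau)^p$ is a $p$-th power in the fraction field of $R/\pi$, but not in $R/\pi$. So the torsor is trivial over $R_{(\pi)}$ and non-trivial over $R$.

**7.3 The group $G$ cannot be arbitrary** Let $R=O[a,b]_{(\pi,a,b)}$, and take $f=a$ and $u=1+b$ in 7.2. The resulting torsor under the flat affine $R$-group $H_a$ is trivial over $R[1/a]$, but not over $R$.

## References

[An] S. Anantharaman: *Schémas en groupes, espaces homogènes et espaces algébriques sur une base de dimension 1*, Mém. Soc. Math. France **33** (1973).

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud: *Néron models*, Springer (1990).

[BČS] A. Bouthier, K. Česnavičius, F. Scavia: *Generically trivial torsors under constant groups*, preprint (2025).

[Br] M. Brion: *Some structure theorems for algebraic groups*, Proc. Sympos. Pure Math. **94** (2017).

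[ČF] K. Česnavičius, R. Fedorov: *Unramified Grothendieck–Serre for isotropic groups*, arXiv:2311.08660.

[CTO] J.-L. Colliot-Thélène, M. Ojanguren: *Espaces principaux homogènes localement triviaux*, Publ. Math. IHES **75** (1992).

[CGP] B. Conrad, O. Gabber, G. Prasad: *Pseudo-reductive groups*, 2nd ed., Cambridge University Press (2015).

[El] R. Elkik: *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ENS **6** (1973).

[FP] R. Fedorov, I. Panin: *A proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing infinite fields*, Publ. Math. IHES **122** (2015).

[Gi] P. Gille: *Torseurs sur la droite affine*, Transform. Groups **7** (2002); erratum, **10** (2005).

[Gu] N. Guo: *The Grothendieck–Serre conjecture over semilocal Dedekind rings*, Transform. Groups **27** (2022); arXiv:1902.02315.

[GL] N. Guo, F. Liu: *Grothendieck–Serre for constant reductive group schemes*, arXiv:2301.12460.

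[Ha] G. Harder: *Eine Bemerkung zum schwachen Approximationssatz*, Arch. Math. **19** (1968).

[Li] F. Liu: *The unramified Grothendieck–Serre conjecture*, arXiv:2609.20015.

[Pa] I. Panin: *Proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing a field*, Izv. Math. **84** (2020).

[PR] G. Pappas, M. Rapoport: *Twisted loop groups and their affine flag varieties*, Adv. Math. **219** (2008).

[PY] G. Prasad, J.-K. Yu: *On quasi-reductive group schemes*, with an appendix by B. Conrad, J. Algebraic Geom. **15** (2006). Numbering follows arXiv:math/0405381.

[Ra] M. S. Raghunathan: *Principal bundles admitting a rational section*, Invent. Math. **116** (1994).

[SGA3] M. Demazure, A. Grothendieck: *Schémas en groupes*, Lecture Notes in Math. **151–153**, Springer (1970).

[SP] *The Stacks Project*, stacks.math.columbia.edu.
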